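\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\divg}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Random stirring and the INS system]{Random stirring makes the inhomogeneous Navier-Stokes system homogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inhomogeneous Navier-Stokes system on the two dimensional torus, driven by gravity and by a nondegenerate white-in-time acceleration. We prove that every density bounded from above and away from zero converges almost surely to its mean, exponentially fast in $H^{-1}$. The statistics of the velocity converge to those of the system with constant density. Neither the data nor the Reynolds number are small, and the density is merely measurable. The main tools are a contraction estimate in a negative Sobolev norm and a comparison of Lagrangian flows.
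\end{abstract}

\maketitle

\section{Introduction}

The Navier-Stokes equations with constant density are the reference model of viscous incompressible flow, although many real fluids are mixtures whose density varies from point to point. It is natural to ask when the simpler model describes the more complicated one. We study this question for the inhomogeneous Navier-Stokes system on $\T^2=(\R/2\pi\mathbb Z)^2$,
\begin{equation}\label{INS}
\textrm{(INS)}\;\begin{cases}
\rho_t+v\cdot\nabla\rho=0,\\
\rho(v_t+v\cdot\nabla v)-\nu\Delta v+\nabla p=\rho\,(g+W_t),\\
\divg v=0,\qquad \int_{\T^2}v\,\dd x=0.
\end{cases}
\end{equation}
Here $\nu>0$ is the viscosity and $g\in\R^2$ is the gravity, which may vanish. The gradient $\nabla p$ is periodic, and its mean keeps the mean velocity equal to zero, as is usual for variable density flows in a periodic box \cite{LR}. The stirring $W_t=\partial_tW$ is the derivative of a Wiener process
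\begin{equation}\label{noise}
W(t,x)=\sum_{k\in\mathbb Z^2\setminus\{0\}}q_k\beta_k(t)e_k(x),\qquad c|k|^{-\alpha}\le q_k\le C|k|^{-\alpha},\quad \alpha>5.
\end{equation}
The $\beta_k$ are independent Brownian motions, and $e_k$ equals $|k|^{-1}k^\perp\sin(k\cdot x)$ on one half of the lattice and $|k|^{-1}k^\perp\cos(k\cdot x)$ on the opposite half. We assume that
\begin{equation}\label{dens}
0<\rho_*\le\rho\le\rho^*<\infty,\qquad \int_{\T^2}\rho\,\dd x=1,
\end{equation}
where $\dd x$ is the normalized measure. The last condition only amounts to dividing $\nu$ by the mean density.

The deterministic Cauchy problem is well developed, also for discontinuous densities (see e.g. \cite{LS,PLL,DM13,PZZ,DM19,HSWZ}). The comparison with the homogeneous system was taken up by Mucha, Xue and Zheng \cite{MXZ}. They showed that plane flows of constant density are stable within the unforced three dimensional inhomogeneous system. The perturbation of the density has to be extremely small in $L_2\cap L_\infty$, and they conclude that under this condition the two dynamics agree. These norms of $\rho-1$ are conserved, so a large variation of the density can never become small in this sense. It can disappear only by mixing, that is, in a weak topology. This calls for a persistent force, since an unforced fluid in a container simply comes to rest \cite{DMP}.

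Our aim is to show that, under random stirring, the homogeneous system attracts \emph{all} solutions of \eqref{INS}. Let $u$ solve
\begin{equation}\label{HNS}
\textrm{(HNS)}\;\begin{cases}
u_t+u\cdot\nabla u-\nu\Delta u+\nabla P=W_t,\\
\divg u=0,\qquad \int_{\T^2}u\,\dd x=0,
\end{cases}
\end{equation}
with a periodic pressure $P$. The differences $h:=\rho-1$ and $w:=v-u$ satisfy the perturbed system
\begin{equation}\label{pert}
\begin{cases}
h_t+v\cdot\nabla h=0,\\
\rho(w_t+v\cdot\nabla w+w\cdot\nabla u)-\nu\Delta w+\nabla\pi=-hG,\qquad G:=\nu\Delta u-\nabla P-g,\\
\divg w=0,
\end{cases}
\end{equation}
where $\nabla\pi$ is periodic.

The system (HNS) has a unique stationary measure $\mu$ (see \cite{FM,HM,KS}). Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS1,BBPS2} proved that its flow is chaotic and mixes \emph{passive} scalars exponentially fast; see \cite{CR} for degenerate noise. The density is not passive. It multiplies the time derivative of the velocity, and its oscillation remains of order one forever. For the stochastic (INS) system we know of existence theorems \cite{CE,San}, but of no result on ergodicity or on mixing of the density.

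\medskip

Denote by $H$ the space of divergence free $L_2$ fields with mean zero. By a \emph{solution} of (INS) we mean a pair $(\rho,v)$, adapted to a filtration $(\F_t)$ for which $W$ is a Wiener process, that almost surely satisfies \eqref{INS}, \eqref{dens} and
\begin{gather*}
\rho\in C([0,\infty);L_2),\qquad v\in L_{2,\rm loc}([0,\infty);H^1),\\
v-W\in H^1_{\rm loc}((0,\infty);H)\cap L_{2,\rm loc}((0,\infty);H^2).
\end{gather*}
Such solutions exist for every $v_0\in H$ and every measurable $\rho_0$ obeying \eqref{dens}; see the Appendix. Our results hold for each of them, and uniqueness is not used.

The first theorem is a stability result in which the density is close to a constant only in the weak sense.

\begin{theorem}\label{thm:loc}
There is $\gamma>0$, depending only on $\nu$ and $(q_k)$, with the following property. Let $\mathcal M$ be the event
\begin{equation}\label{mix}
\limsup_{t\to\infty}\frac1t\log\|\rho(t)-1\|_{H^{-1}}\le-\gamma .
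\end{equation}
For all $R,\ep>0$ there is $\delta>0$ such that, for every solution of (INS) and every $t_0>0$,
\[
\PP(\mathcal M\,|\,\F_{t_0})\ge1-\ep\quad\text{on the event}\quad\{\|v(t_0)\|_{L_2}\le R,\ \|\rho(t_0)-1\|_{H^{-1}}\le\delta\}.
\]
\end{theorem}

The second theorem, which is our main result, has no assumption on the data besides \eqref{dens}.

\begin{theorem}\label{thm:glob}
Let $\nu>0$, $g\in\R^2$ and $0<\rho_*\le\rho^*<\infty$ be arbitrary, and let $(\rho,v)$ be a solution of (INS). Then \eqref{mix} holds almost surely. Moreover, for every bounded Lipschitz function $\varphi:H\to\R$,
\begin{equation}\label{law}
\lim_{t\to\infty}\E\,\varphi(v(t))=\int\varphi\,\dd\mu,
\end{equation}
and almost surely
\begin{equation}\label{avg}
\lim_{t\to\infty}\frac1t\int_0^t\varphi(v(r))\,\dd r=\int\varphi\,\dd\mu .
\end{equation}
\end{theorem}

Note that the rate $\gamma$ depends neither on the density contrast nor on gravity. As an application we classify the statistically steady states and describe the long time behavior of density patches.

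\begin{proposition}\label{prop:app}
\begin{enumerate}[(1)]
\item If the law of a solution $(\rho(t),v(t))$ is independent of $t$, then $\rho\equiv1$ almost surely and $v(t)$ has law $\mu$.
\item Let $\rho_0=\rho_1 1_{D_0}+\rho_2 1_{D_0^c}$ with $\rho_1\ne\rho_2$ and $0<|D_0|<1$, and let $D_t=\{\rho(t)=\rho_1\}$. Then almost surely
$\liminf_{t\to\infty}t^{-1}\log\mathrm{Per}(D_t)\ge\gamma$.
\end{enumerate}
\end{proposition}

For Theorem \ref{thm:loc}, the usual passive estimate from $H^1$ to $H^{-1}$ is insufficient. The flows of $v$ and $u$ separate exponentially, so the comparison has to be restarted again and again, and no derivative may be lost at a restart. We prove that the flow of (HNS) contracts one and the same norm $H^{-s}$ in mean square. Such estimates are known for the Kraichnan model \cite{CZDG} and for independent random diffeomorphisms \cite{BFPS}. From the latter work we take the idea of combining a Lasota-Yorke inequality with two-point mixing. The norm $H^{-s}$ changes little under maps that are close to the identity in $C^1$, and the flows of $v$ and $u$ differ by such a map as long as $h$ is weakly small. We iterate this on time intervals of growing length.

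For Theorem \ref{thm:glob} we observe that a shear flow has no convective acceleration, so a fast shear can be imposed on the fluid whatever its density. Two shears make any given density weakly small, and the noise produces them with positive probability. A zero-one law finishes the proof.

\medskip

In physical terms, a stirred mixture forgets its composition. Its components remain unmixed at the microscopic level, but in the long run the fluid moves like a homogeneous one with the mean density. Let us state the limits of the result: it is two dimensional, vacuum is excluded, and all Fourier modes are forced.

Section \ref{sec:prel} collects linear estimates and the known facts on (HNS). Theorem \ref{thm:loc} is proved in Section \ref{sec:loc}, and Theorem \ref{thm:glob} and Proposition \ref{prop:app} in Section \ref{sec:glob}. The Appendix contains the proof of a localization lemma and a comment on existence.

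\section{Preliminaries}\label{sec:prel}

We write $\|\cdot\|$ for the $L_2$-norm and $\Pi$ for the orthogonal projection onto $H$. For functions with mean zero we put $\|f\|_{-s}^2=\sum_{k\neq0}|k|^{-2s}|\hat f(k)|^2$. We fix $\sigma\in(\max\{4,\alpha-2\},\alpha-1)$ and set $\HH=H\cap H^\sigma$, so that $\HH\subset C^2$. By \eqref{noise}, $W$ is continuous with values in $\HH$, and the support of its law consists of all continuous paths in $\HH$ starting from zero. Constants may depend on $\nu,(q_k),g,\rho_*,\rho^*$, except in statements about (HNS), where they depend only on $\nu$ and $(q_k)$.

\subsection{Linear estimates}

The first lemma is an instance of the perturbation argument of Meyers \cite{Mey}. It gives Lipschitz velocities without differentiating the equation in time.

\begin{lemma}\label{lem:Stokes}
There is $q\in(2,3]$ with the following property. Let $I=(t_0,t_1)$ have length at most $2$, and let $\rho:\T^2\times I\to[\rho_*,\rho^*]$ be measurable. If $z\in H^1(I;H)\cap L_2(I;H^2)$ solves
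\[
\Pi(\rho z_t)-\nu\Delta z=\Pi f,\qquad z(t_0)=0,
\]
with $f\in L_q(\T^2\times I)$, then $\|z\|_{L_q(I;W^2_q)}\le C\|f\|_{L_q(\T^2\times I)}$.
\end{lemma}

\begin{proof}
Let $\mathcal Tf:=\rho^*y_t$, where $\rho^*y_t-\nu\Delta y=\Pi f$ and $y(t_0)=0$. Testing with $y_t$ shows that $\mathcal T$ has norm at most $1$ on $L_2$. By maximal regularity it is bounded on $L_3$. Interpolation gives $q>2$ such that $(1-\rho_*/\rho^*)\|\mathcal T\|_{L_q\to L_q}<1$. The function $Z=\rho^*z_t$ satisfies $Z=\mathcal T((1-\rho/\rho^*)Z)+\mathcal Tf$, and the Neumann series for this equation converges both in $L_2$ and in $L_q$. Hence $\|z_t\|_{L_q}\le C\|f\|_{L_q}$, and the bound on $\nabla^2z$ follows from the equation.
\end{proof}

\begin{lemma}\label{lem:tr}
\begin{enumerate}[(1)]
\item If $\Psi$ is a volume preserving $C^1$ diffeomorphism of $\T^2$ and $0\le s\le1$, then $\|f\circ\Psi^{-1}\|_{-s}\le\|D\Psi\|_{L_\infty}^s\|f\|_{-s}$.
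\item Let $h$ be a bounded solution, with mean zero, of $h_t+\divg(hv)=0$ on $[t_0,t_1]$, where $v\in L_2(t_0,t_1;H\cap H^1)$. Let $U\in L_1(t_0,t_1;C^1)$ be divergence free, with flow $\Theta_t$ starting at time $t_0$. Then
\[
\|h(t)-h(t_0)\circ\Theta_t^{-1}\|_{-1}\le\|h\|_{L_\infty}\int_{t_0}^t\exp\Big(\int_r^t\|\nabla U\|_{L_\infty}\Big)\|v(r)-U(r)\|\,\dd r.
\]
\item For all $K,\ep>0$ there is $\delta>0$ such that, if $h,v$ are as in (2) on $[t_0,t_0+2]$, with $\|h\|_{L_\infty}+\|\nabla v\|_{L_2(t_0,t_0+2;L_2)}\le K$ and $\|h(t_0)\|_{-1}\le\delta$, then $\|h(t)\|_{-1}\le\ep$ on $[t_0,t_0+2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is clear for $s=0$, follows by duality for $s=1$, and by interpolation in between. For (2), test the equation with $(r,x)\mapsto\psi(\Theta_t\circ\Theta_r^{-1}(x))$, where $\psi$ is smooth and $\|\nabla\psi\|\le1$.

If (3) fails, there are $h^n,v^n$ with $\|h^n(t_0)\|_{-1}\to0$ and $\sup_t\|h^n(t)\|_{-1}>\ep$. As $h^n_t$ is bounded in $L_2(H^{-1})$, along a subsequence $h^n\to h$ in $C(H^{-1})$ and $v^n\rightharpoonup v$ in $L_2(H^1)$. Then $h$ is a bounded solution of $h_t+\divg(hv)=0$ with $h(t_0)=0$. By \cite{DL} it vanishes, which is a contradiction.
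\end{proof}

The next lemma says that at high frequencies a diffeomorphism acts like its derivative. Its proof is in the Appendix.

\begin{lemma}\label{lem:loc}
Let $0<s\le1/2$. There is $C_0=C_0(s)$ with the following property. For each $M\ge1$ there are a constant $C_M$, finitely many points $x_j$ and a smooth partition of unity $(\chi_j)$, with supports of diameter at most $1$, such that the following holds. Let $f\in L_2(\T^2)$ have mean zero, and regard $f_j=\chi_jf$ as a compactly supported function on $\R^2$. Then
\begin{equation}\label{loc1}
\sum_j\int_{\R^2}|\xi|^{-2s}|\hat f_j(\xi)|^2\dd\xi\le C_0\|f\|_{-s}^2+C_M\|f\|_{-1}^2 .
\end{equation}
Moreover, for every volume preserving diffeomorphism $\Phi$ with $\|D\Phi\|_{C^1}\le M$,
\begin{equation}\label{loc2}
\|f\circ\Phi^{-1}\|_{-s}^2\le C_0\sum_j\int_{\R^2}|D\Phi(x_j)\xi^\perp|^{-2s}|\hat f_j(\xi)|^2\dd\xi+C_M\|f\|_{-1}^2 .
\end{equation}
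\end{lemma}

\subsection{The Lagrangian flow of (HNS)}

Let $u$ solve \eqref{HNS} with $u(0)=u_0$, and let $\Phi_t$ be its flow. We use the following results of \cite{BBPS2}, which rest on the positivity of the Lyapunov exponent proved in \cite{BBPS1}. They are the super-Lyapunov estimate, the decay of the twisted projective semigroup, and the geometric ergodicity of the two-point process.

\begin{theorem}[\cite{BBPS2}]\label{thm:BBPS}
There are $\beta\ge1$, $\eta,p,\lambda>0$ and $\kappa\in(0,1)$ such that, with
\[
V(u):=(1+\|u\|_\HH^2)^\beta\exp\big(\eta\|\mathrm{curl}\,u\|^2\big),\qquad V_t:=V(u(t)),
\]
the following holds for all $u_0\in\HH$.
\begin{enumerate}[(a)]
\item $\E\sup_{t\le1}V_t\le CV_0$, and for $m=1,2$ and every $K\ge0$,
\[
\E\Big[\exp\Big(K\int_0^1\|\nabla u\|_{L_\infty}\dd t\Big)V_1^m\Big]\le C_KV_0^{\kappa m}.
\]
\item For all $x\in\T^2$, $|\xi|=1$ and $t\ge0$, we have $\E\,|D\Phi_t(x)\xi|^{-p}\le CV_0e^{-\lambda t}$.
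\item For all $x\ne y$, $t\ge0$ and bounded continuous $\varphi$ on $\HH\times\T^2\times\T^2$,
\[
\Big|\E\,\varphi(u(t),\Phi_t(x),\Phi_t(y))-\int\varphi\,\dd\mu\,\dd x'\dd y'\Big|\le\frac{CV_0\,e^{-\lambda t}}{\mathrm{dist}(x,y)}\,\|\varphi\|_{L_\infty}.
\]
\end{enumerate}
\end{theorem}

We also need the standard smoothing estimate: there is $b\ge1$ such that, for $u_0\in H$ and $m\ge1$,
\begin{equation}\label{smooth}
\E\sup_{0<t\le2}\big(t^b\|u(t)\|_\HH\big)^m\le C_m(1+\|u_0\|)^{N_m}.
\end{equation}
For integer Sobolev indices see \cite[Section 2.4]{KS}. One application of Duhamel's formula then gives the index $\sigma$.

\section{Proof of Theorem \ref{thm:loc}: stability with well mixed density}\label{sec:loc}

\subsection{A priori estimates}

\subsubsection{A priori estimates for (HNS)}

Put $S_tf:=f\circ\Phi_t^{-1}$.

\begin{proposition}\label{prop:contr}
There are $s\in(0,1/2]$ and $\gamma>0$ such that, for all $u_0\in\HH$, all deterministic $f\in L_2$ with mean zero and all $t\in\N$,
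\begin{equation}\label{contr}
\E\|S_tf\|_{-s}^2\le CV_0\,e^{-4\gamma t}\|f\|_{-s}^2 .
\end{equation}
\end{proposition}

\begin{proof}
All times in this proof are integers. We iterate (a), using the Markov property, $V\ge1$ and Jensen's inequality. For $t\ge1$ and $m=1,2$ this gives
\begin{equation}\label{iter}
\E\big[\|D\Phi_t\|_{L_\infty}^{2}V_t^m\big]\le e^{C_1t}V_0^{\kappa m},\qquad \E V_t^2\le CV_0^{2\kappa^t}.
\end{equation}

{\bf Step 1: Low frequencies.} For $k\ne0$, property (c) and Young's convolution inequality yield
\[
\E|\widehat{S_tf}(k)|^2=\iint f(x)f(y)\,\E\,e^{-ik\cdot(\Phi_t(x)-\Phi_t(y))}\dd x\,\dd y\le CV_0e^{-\lambda t}\|f\|^2 .
\]
We sum this over $|k|\le e^{\lambda t/4}$, and use $\|S_tf\|=\|f\|$ for the other modes. The result is the first of the estimates
\[
\E\|S_tf\|_{-1}^2\le CV_0e^{-\lambda t/2}\|f\|^2,\qquad \E\|S_tf\|_{-1}^2\le V_0e^{C_1t}\|f\|_{-1}^2,
\]
and the second follows from Lemma \ref{lem:tr}(1) and \eqref{iter}. Apply them to the parts of $f$ with frequencies below and above $N=e^{(C_1+\lambda)t}$, respectively. With
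\[
s:=\min\Big\{\frac p4,\ \frac{\lambda}{8(C_1+\lambda)}\Big\}
\]
we get
\begin{equation}\label{low}
\E\|S_tf\|_{-1}^2\le CV_0\big(e^{-\lambda t/2}N^{2s}+e^{C_1t}N^{2s-2}\big)\|f\|_{-s}^2\le CV_0e^{-\lambda t/4}\|f\|_{-s}^2 .
\end{equation}

{\bf Step 2: A Lasota-Yorke inequality.} We claim that for some $T\in\N$,
\begin{equation}\label{LY}
\E\big[V_T\|S_Tf\|_{-s}^2\big]\le\tfrac12V_0\|f\|_{-s}^2+C\|f\|_{-1}^2 .
\end{equation}
If $\kappa^T\le1/2$ and $|\xi|=1$, then (b), \eqref{iter} and H\"older's inequality give
\begin{equation}\label{symbol}
\E\big[V_T|D\Phi_T(x)\xi|^{-2s}\big]\le CV_0^{\kappa^T}\big(CV_0e^{-\lambda T}\big)^{2s/p}\le C_2V_0e^{-2s\lambda T/p}.
\end{equation}
Fix $T$ so large that, in addition, $C_0^2C_2e^{-2s\lambda T/p}\le1/4$.

By Lemma \ref{lem:tr}(1) and \eqref{iter}, the left-hand side of \eqref{LY} is at most $e^{C_1T}V_0^\kappa\|f\|_{-s}^2$. This proves \eqref{LY} when $V_0$ exceeds some constant $R_1$.

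Let now $V_0\le R_1$, and put $\mathcal A=\{\|D\Phi_T\|_{C^1}\le M\}$. By (a), $\sup_{t\le T}\|u\|_{C^2}$ is bounded in probability, uniformly in such $u_0$. Thus $\PP(\mathcal A^c)\to0$ uniformly as $M\to\infty$. By \eqref{iter} with $m=2$ and the Cauchy-Schwarz inequality, we can fix $M$ such that
\[
\E\big[1_{\mathcal A^c}V_T\|S_Tf\|_{-s}^2\big]\le\tfrac14\|f\|_{-s}^2 .
\]
On $\mathcal A$ we use \eqref{loc2}. The points $x_j$ and the functions $f_j$ are deterministic, so the expectation can be taken under the integral. Then \eqref{symbol} and \eqref{loc1} give
\[
\E\big[1_{\mathcal A}V_T\|S_Tf\|_{-s}^2\big]\le\tfrac14V_0\|f\|_{-s}^2+C\|f\|_{-1}^2 .
\]
The last two inequalities prove \eqref{LY}.

{\bf Step 3: Iteration.} Let $y_n=\E[V_{nT}\|S_{nT}f\|_{-s}^2]$. The Markov property, \eqref{LY} and \eqref{low} imply
\[
y_{n+1}\le\tfrac12y_n+CV_0e^{-\lambda nT/4}\|f\|_{-s}^2 .
\]
Hence $y_n\le CV_0e^{-4\gamma nT}\|f\|_{-s}^2$ for some $\gamma>0$. Times between $nT$ and $(n+1)T$ are covered by \eqref{iter}.
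\end{proof}

From now on $s$ and $\gamma$ are the numbers in Proposition \ref{prop:contr}.

\subsubsection{A priori estimates for (INS)}

The estimates below also apply to (HNS), which is the case $\rho\equiv1$.

\begin{lemma}\label{lem:energy}
For $m\ge1$ and $t\ge t_0>0$,
\[
\E\Big[\sup_{[t,t+1]}\|v\|^{2m}+\Big(\int_t^{t+1}\|\nabla v\|^2\dd r\Big)^m\,\Big|\,\F_{t_0}\Big]\le C_m(1+\|v(t_0)\|^{2m}).
\]
\end{lemma}

\begin{proof}
Write $z=v-W$ and $\mathcal E=\int\rho|z+W|^2\dd x$. This expression is quadratic in $W$, and for fixed $W$ it is absolutely continuous in time. It\^o's formula gives
\[
\dd\mathcal E+2\nu\|\nabla v\|^2\dd t=\Big(2\int\rho\,g\cdot v\,\dd x+\sum_kq_k^2\int\rho|e_k|^2\dd x\Big)\dd t+2\sum_kq_k\Big(\int\rho\,v\cdot e_k\,\dd x\Big)\dd\beta_k .
\]
By Poincar\'e's inequality, the drift of $\mathcal E$ is at most $C-c\,\mathcal E-\nu\|\nabla v\|^2$. The quadratic variation has density at most $C\mathcal E$. It\^o's formula for $\mathcal E^m$ therefore bounds its conditional moments uniformly in time, and the Burkholder-Davis-Gundy inequality gives the claim.
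\end{proof}

We record a pathwise version. Let $\phi\in\HH$, $Y=W-W(t_0)+\phi$ and $z=v-Y$. Then
\[
\rho(z_t+v\cdot\nabla z+z\cdot\nabla Y+Y\cdot\nabla Y-g)-\nu\Delta z+\nabla p=\nu\Delta Y,
\]
and therefore
\begin{equation}\label{path}
\frac12\frac{\dd}{\dd t}\|\sqrt\rho z\|^2+\nu\|\nabla z\|^2\le\|\nabla Y\|_{L_\infty}\|\sqrt\rho z\|^2+C\big(1+\|Y\cdot\nabla Y\|+\|\Delta Y\|\big)\|\sqrt\rho z\| .
\end{equation}

\begin{lemma}\label{lem:reg}
Let $I=[t_0,t_0+\ell]$ with $t_0>0$ and $0<\ell\le2$, and let $J$ be the second half of $I$. If $Q\ge2$ and
\[
\sup_I\|v\|+\|\nabla v\|_{L_2(I;L_2)}+\sup_I\|W-W(t_0)\|_\HH\le Q,
\]
then
\[
\sup_J\|v\|_{H^1}+\|(v-W)_t\|_{L_2(J;L_2)}+\|v\|_{L_q(J;W^2_q)}\le C_\ell\,e^{CQ^4}.
\]
\end{lemma}

\begin{proof}
With $Y=W-W(t_0)$ and $z=v-Y$ we have
\[
\Pi(\rho z_t)-\nu\Delta z=\Pi F,\qquad F=\rho g+\nu\Delta Y-\rho\,v\cdot\nabla v .
\]
We test with $z_t$, estimate $\nabla^2z$ from the equation, and use $\|v\cdot\nabla v\|^2\le C\|v\|\|\nabla v\|^2\|\nabla^2v\|$. This gives
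\begin{equation}\label{H1}
\frac{\dd}{\dd t}\|\nabla z\|^2+c\big(\|z_t\|^2+\|\nabla^2z\|^2\big)\le CQ^2(1+\|\nabla v\|^2)(\|\nabla z\|^2+Q^2).
\end{equation}
At some time in the first quarter of $I$ we have $\|\nabla z\|^2\le CQ^2/\ell$. On the remaining three quarters, Gr\"onwall's inequality bounds $z$ in $L_\infty(H^1)\cap L_2(H^2)$, and $z_t$ in $L_2(L_2)$, by $C_\ell e^{CQ^4}$. There $\nabla v\in L_4(L_4)$ and $v\in L_\infty(L_{12})$, so $F\in L_3(L_3)$ with a bound of the same form. It remains to apply Lemma \ref{lem:Stokes} to $\chi(t)z$, where $\chi=0$ on the first quarter of $I$ and $\chi=1$ on $J$.
\end{proof}

\subsubsection{A priori estimates for the perturbed system \eqref{pert}}\label{sss:pert}

Let $a>2$ and $T\in\N$, $T\ge1$. Let $u$ be the solution of (HNS) on $[a-1,\infty)$ with
\[
u(a-1)=v(a-1),
\]
and let $\Phi$ be its flow map from time $a$ to time $a+T$. We start one unit of time early so that $u(a)$, which is $\F_a$-measurable, belongs to $\HH$. With $I_j=[a+j,a+j+1]$, define
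\begin{align*}
Q(a,T):=2&+\max_{-2\le j<T}\Big(\sup_{I_j}\|v\|+\|\nabla v\|_{L_2(I_j;L_2)}+\sup_{I_j}\|W-W(a+j)\|_\HH\Big)\\
&+\sup_{I_{-1}}\|u\|+\|\nabla u\|_{L_2(I_{-1};L_2)}+\sup_{a-1<t\le a+T}\min\{1,t-a+1\}^b\|u(t)\|_\HH .
\end{align*}
On each unit interval, Lemma \ref{lem:energy} and \eqref{smooth} bound all moments of these quantities. Hence, for $m\ge1$ and $0<t_0\le a-2$,
\begin{equation}\label{Qmom}
\E\big[Q(a,T)^m\,\big|\,\F_{t_0}\big]\le C_mT(1+\|v(t_0)\|)^{N_m}.
\end{equation}

The following comparison is deterministic.

\begin{proposition}\label{prop:comp}
There are $\theta,C_*>0$ with the following property. Let $Q=Q(a,T)$, and let $\ep>0$ satisfy
\begin{equation}\label{small}
\sup_{[a-1,a]}\|h\|_{-1}\le\ep,\qquad e^{C_*Q^4T}\ep^\theta\le1 .
\end{equation}
Then
\begin{gather}
\sup_{[a,a+T]}\|v-u\|\le e^{C_*Q^4T}\ep^\theta,\label{comp1}\\
\sup_{[a,a+T]}\|h\|_{-1}\le e^{C_*QT}\|h(a)\|_{-1},\label{comp2}\\
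\|h(a+T)\|_{-s}\le2\,\|h(a)\circ\Phi^{-1}\|_{-s}.\label{comp3}
\end{gather}
\end{proposition}

\begin{proof}
Note that $\ep\le1$. We test \eqref{pert} with $w$ and use
\begin{gather*}
\Big|\int\rho(w\cdot\nabla u)\cdot w\,\dd x\Big|\le C\|\nabla u\|\|w\|\|\nabla w\|,\qquad
\Big|\int hG\cdot w\,\dd x\Big|\le C\|h\|_{-1}\|G\|_{H^2}\|\nabla w\| .
\end{gather*}
Since $\|G\|_{H^2}\le C(1+\|u\|_\HH)^2$, we obtain
\begin{equation}\label{wen}
\frac{\dd}{\dd t}\|\sqrt\rho w\|^2\le C\|\nabla u\|^2\|\sqrt\rho w\|^2+C(1+\|u\|_\HH)^4\|h\|_{-1}^2 .
\end{equation}

{\bf Step 1: The interval $[a-1,a]$.} On each $I_j$ with $-1\le j<T$, the norms in Lemma \ref{lem:reg} are at most $e^{CQ^4}$. In particular $\|u(a-1)\|_{H^1}\le e^{CQ^4}$. So \eqref{H1}, applied to $u$, gives a bound of the same form for $\|(u-W)_t\|_{L_2(I_{-1};L_2)}$. As $w=(v-W)-(u-W)$ vanishes at time $a-1$,
\[
\|w(a-1+\tau)\|\le e^{CQ^4}\tau^{1/2},\qquad0<\tau\le1 .
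\]
On $[a-1+\tau,a]$ we have $\|u\|_\HH\le Q\tau^{-b}$. We apply \eqref{wen} there and choose $\tau=\ep^{1/(4b)}$, which gives
\[
\|w(a)\|\le e^{CQ^4}\big(\tau^{1/2}+\tau^{-2b}\ep\big)\le 2e^{CQ^4}\ep^{1/(8b)} .
\]

{\bf Step 2: The interval $[a,a+T]$.} Here $\|u\|_\HH\le Q$. By Lemma \ref{lem:tr}(1) and (2) with $U=u$, we have $\|h\|_{-1}\le\Lambda$, where
\[
\Lambda'=\|\nabla u\|_{L_\infty}\Lambda+\|h\|_{L_\infty}\|w\|,\qquad\Lambda(a)=\ep .
\]
Together with \eqref{wen}, this shows that $y=\|\sqrt\rho w\|^2+\Lambda^2$ satisfies $y'\le CQ^4y$. Thus
\[
\sup_{[a,a+T]}\|w\|\le e^{CQ^4T}\ep^{1/(8b)}.
\]
Because $q>2$, there is $\vartheta\in(0,1)$ such that $\|w\|_{C^1}\le C\|w\|^\vartheta\|w\|_{W^2_q}^{1-\vartheta}$. With $\theta=\vartheta/(8b)$, the bounds of Lemma \ref{lem:reg} on the intervals $I_j$ now give
\begin{equation}\label{omega}
\omega:=\int_a^{a+T}\|w\|_{C^1}\dd t\le e^{CQ^4T}\ep^\theta .
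\end{equation}
For large $C_*$ we obtain \eqref{comp1}, and $\omega\le1$ by \eqref{small}.

{\bf Step 3: The flows.} Let $X_t$ and $\Phi_t$ be the flows of $v$ and $u$ starting at time $a$, and put
\[
A=1+\int_a^{a+T}\big(\|\nabla u\|_{L_\infty}+\|\nabla^2u\|_{L_\infty}\big)\dd t\le CQT .
\]
The derivatives of both flows and of their inverses are bounded by $e^A$. As $h(t)=h(a)\circ X_t^{-1}$, Lemma \ref{lem:tr}(1) gives \eqref{comp2}. Next, $|X_t-\Phi_t|\le e^A\omega$, and
\[
\frac{\dd}{\dd t}(DX_t-D\Phi_t)=Du(\Phi_t)(DX_t-D\Phi_t)+\big(Du(X_t)-Du(\Phi_t)+Dw(X_t)\big)DX_t .
\]
Hence $|DX_t-D\Phi_t|\le e^{2A}(Ae^A+1)\omega\le e^{4A}\omega$. The volume preserving map $\Psi=X_{a+T}\circ\Phi^{-1}$ therefore satisfies $\|D\Psi\|_{L_\infty}\le1+e^{5A}\omega$. By \eqref{omega} and \eqref{small}, this is at most $2$ when $C_*$ is large. Since $h(a+T)=(h(a)\circ\Phi^{-1})\circ\Psi^{-1}$, Lemma \ref{lem:tr}(1) yields \eqref{comp3}.
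\end{proof}

The essential feature of \eqref{comp3} is that the feedback of the density costs a bounded factor, with no additive error.

\subsection{Exponential decay}

Fix $R,\ep>0$. Probabilities are now conditional on $\F_{t_0}$, on the event $\{\|v(t_0)\|\le R\}$. For a large integer $n_0$ and $n\ge n_0$, set
\[
a_{n_0}=t_0+2,\qquad a_{n+1}=a_n+n,\qquad L_n=\gamma\,n(n-1)/2 .
\]
Let $u^n$, $\Phi^n$ and $Q_n$ be the objects of Section \ref{sss:pert} for $(a,T)=(a_n,n)$.

\smallskip
{\bf Step 1: Exceptional events.} Define $B_n=\{Q_n>n^{1/8}\}$ and
\[
B_n'=\Big\{\|u^n(a_n)\|_\HH\le n^{1/8},\ \ \|h(a_n)\circ(\Phi^n)^{-1}\|_{-s}>\tfrac12e^{-\gamma n}\|h(a_n)\|_{-s}\Big\}.
\]
By \eqref{Qmom} with $m=24$, we have $\PP(B_n)\le C(R)n^{-2}$. Both $u^n(a_n)$ and $h(a_n)$ are $\F_{a_n}$-measurable, and the later increments of $W$ are independent of $\F_{a_n}$. So Proposition \ref{prop:contr} applies conditionally on $\F_{a_n}$, and Chebyshev's inequality gives
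\[
\PP(B_n')\le C\exp(Cn^{1/4}-2\gamma n).
\]
The constants do not depend on $n_0$. For large $n_0$, the union of all $B_n$ and $B_n'$ with $n\ge n_0$ thus has probability at most $\ep/2$.

\smallskip
{\bf Step 2: Induction.} Consider the statement
\begin{equation}\label{ind}
\|h(a_n)\|_{-s}\le e^{-L_n},\qquad\sup_{[a_n-1,a_n]}\|h\|_{-1}\le e^{-L_n/2}.
\end{equation}
Suppose it holds for some $n\ge n_0$, and that neither $B_n$ nor $B_n'$ occurs. If $n_0$ is large, then $C_*Q_n^4n\le C_*n^{3/2}\le\theta L_n/2$, so Proposition \ref{prop:comp} applies. As $\|u^n(a_n)\|_\HH\le Q_n$, inequality \eqref{comp3} gives
\[
\|h(a_{n+1})\|_{-s}\le e^{-\gamma n}\|h(a_n)\|_{-s}\le e^{-L_{n+1}} .
\]
By \eqref{comp2}, again for large $n_0$,
\begin{equation}\label{between}
\sup_{[a_n,a_{n+1}]}\|h\|_{-1}\le\exp(C_*n^{9/8}-L_n)\le e^{-L_{n+1}/2}.
\end{equation}
This is \eqref{ind} for $n+1$. We now fix $n_0$.

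\smallskip
{\bf Step 3: The initial step.} By Lemma \ref{lem:energy} there is $K=K(R,\ep)$ such that
\[
\|h\|_{L_\infty}+\|\nabla v\|_{L_2(t_0,t_0+2;L_2)}\le K
\]
with probability at least $1-\ep/2$. We use Lemma \ref{lem:tr}(3) and $\|h\|_{-s}\le\|h\|_{-1}^s\|h\|^{1-s}$. They provide $\delta>0$ such that, on this event, $\|h(t_0)\|_{-1}\le\delta$ implies \eqref{ind} for $n=n_0$.

Consequently, with probability at least $1-\ep$, estimate \eqref{between} holds for all $n\ge n_0$. Since $a_n=n^2/2+O(n)$, this implies \eqref{mix}. Theorem \ref{thm:loc} is proved.

\section{Proof of Theorem \ref{thm:glob}: global stability with arbitrary density}\label{sec:glob}

\subsection{Mixing of the density}

We first show that the regime of Theorem \ref{thm:loc} can be reached from any state.

\begin{proposition}\label{prop:reach}
Let $R_0=1+2\sqrt{\rho^*/\rho_*}$. For all $R,\delta>0$ there are $\tau_*,p_*>0$ such that, for every solution and every $t_0>0$,
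\[
\PP\big(\|v(t_0+\tau_*)\|\le R_0,\ \|h(t_0+\tau_*)\|_{-1}\le\delta\ \big|\ \F_{t_0}\big)\ge p_*\quad\text{on }\{\|v(t_0)\|\le R\}.
\]
\end{proposition}

\begin{proof}
{\bf Step 1: Two shears.} Let
\[
\Theta_1(x)=(x_1+K_1\cos x_2,\,x_2),\qquad\Theta_2(x)=(x_1,\,x_2+K_2\cos x_1),\qquad\Theta=\Theta_2\circ\Theta_1 .
\]
Let $f\in L_2$ have mean zero, and let $\bar f(x_2)$ be its average in $x_1$. The functions $e^{iK\cos(\cdot)}$ tend weakly to zero as $|K|\to\infty$. Hence $f\circ\Theta_1^{-1}\to\bar f$ as $K_1\to\infty$, and $\bar f\circ\Theta_2^{-1}\to0$ as $K_2\to\infty$, weakly in $L_2$ and thus strongly in $H^{-1}$. Choosing first $K_2$ and then $K_1$, we achieve
\begin{equation}\label{shear}
\|f\circ\Theta^{-1}\|_{-1}<\delta/3 .
\end{equation}
For fixed $\Theta$, condition \eqref{shear} is open in $H^{-1}$. The set of all $f=\rho-1$ with \eqref{dens} is compact in $H^{-1}$, so finitely many pairs $(K_1,K_2)$ suffice for all such $f$. We take the first pair on this list that works for $f=h(t_0)$. This choice is $\F_{t_0}$-measurable.

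{\bf Step 2: Imposing the shears.} Choose $\psi_1\in C_c^\infty(0,\frac12)$ and $\psi_2\in C_c^\infty(\frac12,1)$ with integral one. For $0<\tau\le1$ put
\[
U(t)=\frac{K_1}\tau\,\psi_1\Big(\frac{t-t_0}\tau\Big)(\cos x_2,0)+\frac{K_2}\tau\,\psi_2\Big(\frac{t-t_0}\tau\Big)(0,\cos x_1).
\]
The flow of $U$ from $t_0$ to $t_1=t_0+\tau$ is $\Theta$. Moreover $U\cdot\nabla U=0$, and $\int_{t_0}^{t_1}\|U\|_\HH\,\dd t$ is independent of $\tau$. Let $Y=W-W(t_0)$. The event
\[
\sup_{[t_0,t_1]}\|Y-U\|_\HH\le1
\]
has conditional probability bounded below by a positive constant depending on $\tau$ and on the finite list. On this event
\[
\|\nabla Y\|_{L_\infty}+\|Y\cdot\nabla Y\|+\|\Delta Y\|\le C(1+\|U\|_\HH).
\]
By \eqref{path}, $z=v-Y$ is then bounded in $L_\infty(t_0,t_1;L_2)\cap L_2(t_0,t_1;H^1)$ by a constant $R'$ independent of $\tau$. In particular $\|v-U\|\le R'+1$, and Lemma \ref{lem:tr}(2) gives
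\[
\|h(t_1)-h(t_0)\circ\Theta^{-1}\|_{-1}\le C(R,\delta)\,\tau .
\]
Fix $\tau$ so that the right-hand side is at most $\delta/3$. Then $\|h(t_1)\|_{-1}\le2\delta/3$. Lemma \ref{lem:reg} with $\ell=\tau$ also gives a deterministic bound $\|v(t_1)\|_{H^1}\le R''$.

{\bf Step 3: Stopping the fluid.} There is a finite set of trigonometric polynomials in $H$ whose unit neighborhoods in $L_2$ cover the ball of radius $R''$ in $H\cap H^1$. Let $\phi$ be the first of them with $\|v(t_1)-\phi\|\le1$. For $\tau'\in(0,1]$ and $t_2=t_1+\tau'$, consider the event
\[
\sup_{t_1\le t\le t_2}\Big\|W(t)-W(t_1)+\frac{t-t_1}{\tau'}\,\phi\Big\|_\HH\le1 .
\]
Its probability conditional on $\F_{t_1}$ is again bounded below. On it, $Y=W-W(t_1)+\phi$ is bounded in $\HH$ independently of $\tau'$, and $\|Y(t_2)\|\le1$. The field $z=v-Y$ satisfies $\|z(t_1)\|\le1$. For small $\tau'$, inequality \eqref{path} therefore gives $\|z\|\le2\sqrt{\rho^*/\rho_*}$ on $[t_1,t_2]$, whence $\|v(t_2)\|\le R_0$. Finally, by Lemma \ref{lem:tr}(2) with $U=0$,
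\[
\|h(t_2)-h(t_1)\|_{-1}\le C(R,\delta)\,\tau'\le\delta/3
\]
for small $\tau'$. The claim holds with $\tau_*=\tau+\tau'$.
\end{proof}

Let $\delta$ be given by Theorem \ref{thm:loc} for the radius $R_0$ and $\ep=1/2$. By Proposition \ref{prop:reach}, for each $R$ there is $p_*(R)>0$ such that
\begin{equation}\label{cond}
\PP(\mathcal M\,|\,\F_n)\ge p_*(R)/2\quad\text{on }\{\|v(n)\|\le R\},\qquad n=1,2,\dots
\end{equation}
Lemma \ref{lem:energy} with $t_0=1$ and Fatou's lemma show that $\liminf_n\|v(n)\|<\infty$ almost surely. So \eqref{cond} gives $\limsup_n\PP(\mathcal M\,|\,\F_n)>0$ almost surely. By L\'evy's zero-one law, $\PP(\mathcal M\,|\,\F_n)\to1_{\mathcal M}$. Therefore $\PP(\mathcal M)=1$.

\subsection{Statistics of the velocity}

We may assume that $|\varphi|\le1$ and $\int\varphi\,\dd\mu=0$. For the solution $u$ of Section \ref{sss:pert}, property (c) gives
\begin{equation}\label{erg}
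\big|\E[\varphi(u(a+r))\,|\,\F_a]\big|\le\min\{1,\,CV(u(a))e^{-\lambda r}\},\qquad r\ge0 .
\end{equation}

To prove \eqref{law}, fix $T$ and take $a=t-T$. As $t\to\infty$, the variable $Q(a,T)$ is bounded in probability by \eqref{Qmom}, while $\sup_{[a-1,a]}\|h\|_{-1}\to0$ almost surely. By \eqref{comp1}, $\|v(t)-u(t)\|\to0$ in probability. Hence
\[
\limsup_{t\to\infty}|\E\,\varphi(v(t))|\le\limsup_{a\to\infty}\E\min\{1,\,CV(u(a))e^{-\lambda T}\}.
\]
Since $\|u(a)\|_\HH\le Q(a,1)$ is bounded in probability, the right-hand side tends to zero as $T\to\infty$.

To prove \eqref{avg}, put $a_n=3+n(n-1)/2$, and let $u^n$ and $Q_n$ correspond to $(a,T)=(a_n,n)$. We apply the Borel-Cantelli lemma conditionally on $\F_1$, using \eqref{Qmom}, and we recall \eqref{mix}. Almost surely, for all large $n$,
\[
Q_n\le n^{1/8},\qquad\sup_{[a_n-1,a_n]}\|h\|_{-1}\le e^{-\gamma n^2/4}.
\]
By \eqref{comp1}, $\sup_{[a_n,a_{n+1}]}\|v-u^n\|\to0$. As $a_{n+1}/a_n\to1$, it suffices to show that
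\[
\frac1{a_N}\sum_{n<N}Z_n\to0,\qquad Z_n:=\int_{a_n}^{a_{n+1}}\varphi(u^n(r))\,\dd r .
\]
By \eqref{erg}, for large $n$,
\[
|\E[Z_n\,|\,\F_{a_n}]|\le C\big(1+\log V(u^n(a_n))\big)\le Cn^{1/4},
\]
so these terms contribute $o(a_N)$. The variables $Z_n-\E[Z_n\,|\,\F_{a_n}]$ are martingale differences bounded by $2n$, and $\sum_nn^2/a_n^2<\infty$. The strong law for martingales completes the proof of Theorem \ref{thm:glob}.

\begin{proof}[Proof of Proposition \ref{prop:app}]
In (1), the law of $\|h(t)\|_{-1}$ is independent of $t$, and $\|h(t)\|_{-1}\to0$ almost surely. Thus $h\equiv0$, and the law of $v(t)$ is $\mu$ by \eqref{law}.

In (2), the distribution function of $\rho(t)$ is conserved \cite{DL}, so $\|h(t)\|_{L_1}$ is a positive constant. Mollification at a scale $r\le1$ gives
\[
\|h(t)\|_{L_1}\le Cr\,\mathrm{Per}(D_t)+Cr^{-1}\|h(t)\|_{-1}.
\]
For large $t$ we take $r$ equal to a large multiple of $\|h(t)\|_{-1}$. Then $\mathrm{Per}(D_t)\ge c\|h(t)\|_{-1}^{-1}$, and \eqref{mix} gives the claim.
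\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:loc}]
We work with the inhomogeneous norms of $H^{-s}(\T^2)$ and $H^{-1}(\T^2)$. On functions with mean zero they are equivalent to $\|\cdot\|_{-s}$ and $\|\cdot\|_{-1}$. We use three classical facts.
\begin{enumerate}[(i)]
\item If the supports of $f'$ and $f''$ are at distance at least $d>0$, then $|\langle f',f''\rangle_{H^{-s}}|\le C_d\|f'\|_{H^{-1}}\|f''\|_{H^{-1}}$. Indeed, the kernel of $(1-\Delta)^{-s}$ is smooth away from the diagonal.
\item If $\chi$ is smooth and $0\le\chi\le1$, then $\|\chi f\|_{H^{-s}}\le\|f\|_{H^{-s}}+C_\chi\|f\|_{H^{-1}}$. Indeed, the commutator of $\chi$ with $(1-\Delta)^{-s/2}$ has order $-1-s$.
\item For functions supported in a ball of radius $1$, the norms of $H^{-s}(\T^2)$, $H^{-s}(\R^2)$ and $\dot H^{-s}(\R^2)$ are equivalent, with constants depending only on $s$.
\end{enumerate}

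Let $(x_j)$ be the square grid of mesh $r=\pi/(2n)$, where the integer $n$ is so large that $M^4r$ is below a small absolute constant. Let $\chi_j\ge0$ be supported in the square of side $2r$ centered at $x_j$. We divide the grid into $16$ classes according to the residues of the indices modulo $4$. Within one class, the supports are at distance at least $2r$ from each other. For a class $\mathcal J$, facts (i) and (ii) give
\[
\sum_{j\in\mathcal J}\|f_j\|_{H^{-s}}^2\le\Big\|\sum_{j\in\mathcal J}\chi_jf\Big\|_{H^{-s}}^2+C_M\|f\|_{-1}^2\le2\|f\|_{H^{-s}}^2+C_M\|f\|_{-1}^2 .
\]
Summing over the classes and using (iii), we obtain \eqref{loc1}.

Let $F_j=f_j\circ\Phi^{-1}$. A $2\times2$ matrix with determinant $\pm1$ has the same operator norm as its inverse. So within one class the supports of the $F_j$ are at distance at least $2r/M$ from each other, and $\|F_j\|_{H^{-1}}\le C_M\|f\|_{-1}$. By (i),
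\begin{equation}\label{glue}
\|f\circ\Phi^{-1}\|_{H^{-s}}^2\le16\sum_j\|F_j\|_{H^{-s}}^2+C_M\|f\|_{-1}^2 .
\end{equation}

Lift $\Phi$ to $\R^2$ and set
\[
y_j=\Phi(x_j),\qquad A_j(x)=y_j+D\Phi(x_j)(x-x_j),\qquad\Psi_j=\Phi\circ A_j^{-1}.
\]
Then $\Psi_j(y_j)=y_j$, $D\Psi_j(y_j)=\mathrm{Id}$ and $|D^2\Psi_j|\le CM^3$. The function $f_j\circ A_j^{-1}$ is supported in $B(y_j,2Mr)$. Take a cut-off $\zeta$ equal to one on this ball, supported in the doubled ball, with $|\nabla\zeta|\le C/(Mr)$. The map $\Psi_j'=\mathrm{id}+\zeta(\Psi_j-\mathrm{id})$ satisfies $|D\Psi_j'-\mathrm{Id}|\le CM^4r\le1/2$. Hence composition with $\Psi_j'$ is bounded on $H^s(\R^2)$ by an absolute constant. Since $\Psi_j$ preserves volume,
\[
\int_{\R^2}F_j\,\psi\,\dd x=\int_{\R^2}(f_j\circ A_j^{-1})(\psi\circ\Psi_j')\,\dd x\qquad\text{for all }\psi\in H^s(\R^2).
\]
By duality and a linear change of the Fourier variable,
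\[
\|F_j\|_{H^{-s}(\R^2)}^2\le C\|f_j\circ A_j^{-1}\|_{H^{-s}(\R^2)}^2\le C\int_{\R^2}|D\Phi(x_j)^{-\mathrm T}\xi|^{-2s}|\hat f_j(\xi)|^2\dd\xi .
\]
Finally, $|D\Phi(x_j)^{-\mathrm T}\xi|=|D\Phi(x_j)\xi^\perp|$. Together with (iii) and \eqref{glue}, this proves \eqref{loc2}.
\end{proof}

We end with a comment on the existence of solutions, which is standard and is not used in the proofs above. Let $\Pi_N$ be the projection onto the modes of $H$ with $|k|\le N$. One solves the semi-Galerkin system
\[
\rho_t+v\cdot\nabla\rho=0,\qquad\Pi_N\big(\rho(z_t+v\cdot\nabla v-g)\big)=\nu\Delta v,\qquad v=z+\Pi_NW,
\]
path by path, with $z\in\Pi_NH$, $z(0)=\Pi_Nv_0$ and a mollified initial density. Its solutions are adapted. The derivations of \eqref{path} and \eqref{H1} use only the test functions $z$, $z_t$ and $\Delta z$, so these estimates hold uniformly in $N$. The usual compactness argument (see \cite{PLL,San}) then gives a solution in our sense on some filtered probability space.

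\end{document}
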